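\documentclass[12pt]{article}
\usepackage{latexsym}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eproof}{{\mbox{\ }~\hfill
\mbox{\large $\Box$} \par \vskip 10pt}}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\db}{\bar\partial}
\newcommand{\pf}{\noindent{\bf Proof}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}

\title{The Osgood condition and sharp quantitative uniqueness for the Lam\'e system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the moduli of continuity for which the Lam\'e system has
the unique continuation property. In every dimension $n\ge2$, strong
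unique continuation holds if the coefficient $\mu$ has an
\emph{Osgood} modulus and $\lambda$ is merely bounded. For every other
modulus even weak unique continuation fails, already in the plane. In
particular, it fails for coefficients which are H\"older continuous of
every order less than one. In the Osgood case we prove a doubling
inequality and a bound on the vanishing order, and we show that this
bound is optimal up to the values of the constants in it.
\end{abstract}

\section{Introduction}\label{sec1}

Let $\Omega\subset\R^n$, $n\ge2$, be open and connected. By a
\emph{modulus} we mean a continuous, concave, nondecreasing function
$\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$ and $\omega(1)=1$.
We consider real measurable Lam\'e coefficients such that, for
$x,y\in\Omega$,
\begin{equation}\label{coef}
\begin{cases}
\mu(x)\ge\delta_0>0,\qquad \lambda(x)+2\mu(x)\ge\delta_0,\qquad
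|\lambda(x)|+|\mu(x)|\le M_0,\\
|\mu(x)-\mu(y)|\le M_0\,\omega(|x-y|),
\end{cases}
\end{equation}
and weak solutions $u\in H^1_{loc}(\Omega;\R^n)$ of the system of
isotropic elasticity
\begin{equation}\label{lame}
\div\sigma(u)=0,\qquad
\sigma(u)=\mu(\nabla u+(\nabla u)^t)+\lambda(\div u)I.
\end{equation}
The system has the strong unique continuation property (SUCP) if the
only solution which vanishes to infinite order at a point, in the
$L^2$ sense, is $u=0$. The modulus satisfies the Osgood condition if
\begin{equation}\label{osgood}
\int_0^1\frac{dr}{\omega(r)}=\infty .
\end{equation}

The SUCP for \eqref{lame} was obtained by Alessandrini and Morassi
\cite{almo} for $\lambda,\mu\in C^{1,1}$. In the plane, Lin and Wang
\cite{lw} reached Lipschitz coefficients, and Escauriaza \cite{es}
removed the regularity of $\lambda$. Lin, Nakamura and Wang \cite{lnw}
proved optimal three-ball inequalities, and hence the SUCP, for
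Lipschitz $\lambda,\mu$ in all dimensions. This was extended to
Lipschitz $\mu$ and bounded $\lambda$ by Lin, Nakamura, Uhlmann and
Wang \cite{lnuw}, and Koch, Lin and Wang \cite{klw} proved doubling
inequalities in the same class. For $n=2$, Davey, Lin and Wang
\cite{dlw} treated $\mu$ in certain second order Sobolev spaces which
contain non-Lipschitz functions. Their hypothesis is not comparable
with ours, and we do not study the Sobolev scale here.

The Lipschitz assumption is regarded as minimal in \cite{lnw} because
of the example of Pli\'s \cite{pl} for scalar equations. That example,
like those of Miller \cite{mi} and Mandache \cite{ma}, is anisotropic
and needs $n\ge3$. For scalar equations Tarama \cite{ta} proved
uniqueness in the Cauchy problem under \eqref{osgood}, and Jeznach
\cite{je} proved the SUCP under \eqref{osgood} and some further
hypotheses. Much less is needed for $\div(\gamma\nabla u)=0$ with
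scalar $\gamma$: Liu \cite{liu} recently proved the SUCP for
$\gamma\in C^{0,1/2}$. In the plane, scalar equations need no
continuity at all \cite{al}. To our knowledge, no counterexample was
known for \eqref{lame}. We show that neither isotropy nor planarity
helps in elasticity: the exact threshold is \eqref{osgood} for all
$n\ge2$.

Both halves of the proof are governed by the initial value problem
\begin{equation}\label{ode}
\tau'=A\tau^2\,\omega(e^{-t}/\tau),\qquad \tau(0)=N,
\end{equation}
where $A>0$ and $N$ is large. One should think of $\tau(t)$ as the
frequency of a solution on the sphere $|x|=e^{-t}$. Let $[0,T)$ be the
largest interval on which $\tau$ exists and $\tau'>4$, and put
\[
\Phi_A(N)=\lim_{t\uparrow T}\tau(t).
\]
For large $N$, this number is finite exactly when \eqref{osgood} holds
(Lemma~\ref{lem-ode}).

For the positive results we use a Carleman weight $e^h$ with
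$h'=\tau$. We mollify $1/\mu$ at the scale $|x|/\tau$, as Liu
\cite{liu} does for the conductivity equation with a constant
parameter $\tau$, and then reduce the system to Poisson equations in
the manner of \cite{lnuw}. Convex weights which exploit the spectral
gap of the sphere come from Koch and Tataru \cite{kt}; see also
\cite{klw}. Weights adapted to an Osgood modulus appear in \cite{ta},
and equation \eqref{ode} without the factor $e^{-t}$ is the one used
by Del Santo and Prizzi \cite{dp} for backward parabolic equations.

For the negative results we observe that the planar system with
constant $\lambda+\mu$ is solved by means of a single complex equation,
\begin{equation}\label{belt}
\db^2W=\nu\,\overline{\partial^2W},\qquad \nu\ \text{real}.
\end{equation}
As in \cite{pl,mi,ma}, the solution passes through a sequence of
increasing frequencies. Here, however, the coefficient cannot be read
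off from an explicit solution. We prescribe only the positive angular
frequencies of $W$. The remaining part of $W$ and the coefficient
$\nu$ are found together by a contraction argument, in Wiener algebras
similar to those of Duchon and Robert \cite{dr}.

Here are the main results. We write $B_r=\{|x|<r\}$ and
$\|u\|_r=\|u\|_{L^2(B_r)}$. For the examples we fix constants
$\lambda_0,\mu_0$ with $\mu_0>0$, $\lambda_0+2\mu_0>0$,
$\lambda_0+\mu_0\ne0$, and a number $\varepsilon>0$, and we use
coefficients on $\R^n$ which satisfy
\begin{equation}\label{near}
\lambda+\mu\equiv\lambda_0+\mu_0,\qquad |\mu-\mu_0|\le\varepsilon,\qquad
|\mu(x)-\mu(y)|\le\varepsilon\,\omega(|x-y|).
\end{equation}

\begin{theorem}\label{thm1}
Let $n\ge2$ and let $\omega$ be a modulus.

{\rm(a)} If \eqref{osgood} holds, then \eqref{lame} has the SUCP for
all coefficients satisfying \eqref{coef}.

{\rm(b)} If \eqref{osgood} fails, then there are coefficients
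satisfying \eqref{near} and a solution $u\in C^1(\R^n)$ of
\eqref{lame} which vanishes near the origin but not in all of $B_1$.
\end{theorem}

\begin{remark}
Part {\rm(a)} covers log-Lipschitz $\mu$. Part {\rm(b)}, with
$\omega(r)$ comparable to $r\log^2r$ near $0$, gives a counterexample
with $\lambda,\mu\in\bigcap_{\alpha<1}C^{0,\alpha}$.
\end{remark}

For $u\in L^2(B_1)$ with $\|u\|_{1/2}>0$, let
$N(u)=1+\log(\|u\|_1/\|u\|_{1/2})$.

\begin{theorem}\label{thm2}
Assume \eqref{osgood}, and \eqref{coef} with $\Omega=B_1$. There are
$A>0$, depending only on $n,M_0,\delta_0$, and $C_1,C>0$, depending
also on $\omega$, with the following property. If $u\in L^2(B_1)$
solves \eqref{lame} and $\|u\|_{1/2}>0$, then
$\Phi=\Phi_A(C_1N(u))$ is finite and
\begin{align}
\|u\|_{2r}&\le e^{C\Phi}\|u\|_r,&&0<r\le1/4,\label{doub}\\
\|u\|_r&\ge r^{C\Phi}\|u\|_1,&&0<r\le1/2.\label{order}
\end{align}
\end{theorem}

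\begin{theorem}\label{thm3}
Let $\omega$ be any modulus. There are $a,C>0$, depending only on
$n,\lambda_0,\mu_0,\varepsilon$, such that for all sufficiently large
$N$ there exist coefficients satisfying \eqref{near} and a solution
$u\in C^1(\R^n)$ of \eqref{lame} with $\|u\|_{1/2}>0$ and
$N(u)\le CN$, for which the following holds. If $\Phi_a(N)<\infty$,
then near the origin $u$ is a homogeneous polynomial of degree at
least $\Phi_a(N)/2$. If $\Phi_a(N)=\infty$, then $u$ vanishes near the
origin.
\end{theorem}

\begin{remark}
Under \eqref{osgood} and for large $N$, the number $\Phi=\Phi_A(N)$
satisfies
\begin{equation}\label{size}
\int_{\Phi^{-1}}^{N^{-1}}\frac{dr}{\omega(r)}\ge\frac Ae,\qquad
\int_{\Phi^{-3}}^{N^{-3}}\frac{dr}{\omega(r)}\le6A .
\end{equation}
For $\omega(r)=r$ one has $\Phi\le e^AN$. If $\omega(r)=r\log(e/r)$
for $r\le1$, then $N^{\alpha}\le\Phi\le N^{\beta}$ with
$1<\alpha<\beta$ depending on $A$. Thus, for log-Lipschitz $\mu$, the
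largest possible vanishing order grows polynomially in $N(u)$, and
faster than some power greater than one.
\end{remark}

\begin{remark}
For $\omega(r)=r$, estimate \eqref{order} gives the optimal three-ball
inequality of {\rm\cite{lnw,lnuw}},
\[
\|u\|_{1/2}\le C\|u\|_r^{\vartheta}\|u\|_1^{1-\vartheta},\qquad
\vartheta=c/\log(1/r).
\]
Conversely, this inequality bounds the vanishing order by a multiple
of $N(u)$. If $\omega(r)/r$ is unbounded, then $\Phi_a(N)/N\to\infty$
by \eqref{size} and Lemma~\ref{lem-ode}{\rm(ii)}. So, by
Theorem~\ref{thm3}, the inequality holds with uniform constants in the
class \eqref{near}, for small $\varepsilon$, if and only if
$\omega(r)=O(r)$.
\end{remark}

\section{Carleman estimates}\label{sec2}

By concavity, $\omega(r)/r$ is nonincreasing, $\omega(r)\ge r$ on
$[0,1]$, and $0\le r\omega'(r)\le\omega(r)$ almost everywhere. To a
solution of \eqref{ode} we associate the functions
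\begin{equation}\label{sqd}
s=e^{-t}/\tau,\qquad q=(A\omega(s))^{1/2},\qquad d=q\tau,
\end{equation}
so that $\tau'=d^2$.

\begin{lemma}\label{lem-ode}
For each $A>0$ there is $N_0=N_0(A,\omega)\ge6$ such that, for
$N\ge N_0$, the time $T$ is finite and the following statements hold.

{\rm(i)} If \eqref{osgood} holds, then $\Phi=\Phi_A(N)<\infty$,
$d(T)=2$, and \eqref{size} holds.

{\rm(ii)} If \eqref{osgood} fails, then $\Phi_A(N)=\infty$.

{\rm(iii)} On $[0,T)$ the function $q$ is nonincreasing, and almost
everywhere
\begin{equation}\label{slow}
d\ge2,\qquad q\le\frac16,\qquad \frac{|q'|}{q}\le\frac d3,\qquad
\frac{\tau'}{\tau}\le\frac d6,\qquad\frac{|d'|}{d}\le\frac d3 .
\end{equation}
\end{lemma}

\pf. Choose $N_0$ with $AN_0>4e$ and $A\omega(1/N_0)\le1/36$. Since
$s$ decreases, so does $q$, and $q\le1/6$. Hence
$\tau'/\tau=qd\le d/6$. From $s'/s=-1-qd$ and $d\ge2$ we get
$0\le-q'/q\le(1+qd)/2\le d/3$. This proves (iii).

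For $t\le1$, as long as $\tau$ exists,
\[
\tau'\ge e^{-1}A\tau^2\omega(1/\tau)\ge e^{-1}AN>4 .
\]
So either $\tau$ blows up at a time $T\le1$, or $T>1$ and
$\int_{1/\tau(1)}^{1/N}dr/\omega(r)\ge A/e$. If \eqref{osgood} fails,
the second alternative is impossible for large $N$, which gives (ii).

Now assume \eqref{osgood} and write $\ell(r)=\omega(r)/r$. Then
$\tau'/\tau=Ae^{-t}\ell(s)$. On $[0,T)$ we have
\[
\frac1{\ell(\tau^{-3})}\le\frac1{\ell(s)}+\frac A\tau .
\]
Indeed, if $s\ge\tau^{-3}$, this follows from the monotonicity of
$\ell$. Otherwise
$\ell(\tau^{-3})\ge\tau^3\omega(s)=\tau\tau'/A\ge\tau/A$. Multiplying
by $\tau'/\tau$ and integrating, we obtain
\[
\frac13\int_{\tau(t)^{-3}}^{N^{-3}}\frac{dr}{\omega(r)}\le A+\frac AN\le2A,
\qquad t<T.
\]
By \eqref{osgood}, $\tau$ is bounded on $[0,T)$. Since $\tau'>4$
there, $T$ is finite and $\tau'(T)=4$. Both parts of \eqref{size} have
been proved along the way.\eproof

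In the rest of this section we assume \eqref{osgood} and $N\ge N_0$.
We continue $\tau$ and $q$ past $T$ as follows. Put $q(t)=q(T)$ for
$t\ge T$. Let $\tau$ solve $\tau'=q^2\tau^2$ until the first time
$T_1\ge T$ at which $\tau\in\Z+\frac12$, and let $\tau$ be constant
afterwards. We still write $s=e^{-t}/\tau$ and $d=q\tau$. For all
$t\ge0$,
\begin{equation}\label{w1}
N\le\tau\le\Phi+1,\qquad d\ge2,\qquad A\omega(s)\le q^2\le1/36 .
\end{equation}
For $t<T_1$ we have $\tau'=d^2$ and \eqref{slow}, while
\begin{equation}\label{w2}
\tau'=q'=0,\qquad d\le4,\qquad\operatorname{dist}(\tau,\Z)=1/2
\qquad\text{for }t>T_1 .
\end{equation}
Let $h(t)=\int_0^t\tau$. We regard functions of $t$ as functions of
$x=e^{-t}\theta$, $\theta\in S^{n-1}$, and set
\[
\|f\|_h^2=\int_{B_1}e^{2h}|f|^2|x|^{-n}dx=\iint e^{2h}|f|^2\,dt\,d\theta .
\]
The first estimate is for the Laplacian with two derivatives on the
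right-hand side.

\begin{lemma}\label{lem-lap}
Let $w$, $G=(G_{ij})$ and $F=(F_i)$ be real $L^2$ functions with
compact support in $B_1\setminus\{0\}$ such that
$\Delta w=\sum\partial_i\partial_jG_{ij}+\sum\partial_iF_i$. Then, both
for $\rho=1$ and for $\rho=q$,
\begin{equation}\label{carl1}
\|\rho qw\|_h\le C(n)\big(\|\rho G\|_h+\|\rho sF\|_h\big).
\end{equation}
\end{lemma}

\pf. In this proof $\lesssim$ involves constants depending only on
$n$. We have $\partial_i=e^t(-\theta_i\partial_t+X_i)$ with smooth
vector fields $X_i$ on $S^{n-1}$. Hence
$|x|^2\sum\partial_i\partial_jG_{ij}$ is a sum of terms
$\partial_t^lDG_{ij}$, where $D$ is a differential operator of order
at most $2-l$ on the sphere. Similarly $|x|^2\sum\partial_iF_i$ is a
sum of terms $\partial_t^lD(e^{-t}F_i)$ with $D$ of order at most
$1-l$.

Expand the equation in a real orthonormal basis of spherical
harmonics. For a harmonic of degree $k$ put $\bar k=k+n-2$,
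$\kappa=k+1$, $D_+=\partial_t+k$ and $D_-=\partial_t-\bar k$. The
corresponding coefficient of $w$, again called $w$, satisfies
\[
D_-D_+w=g_0''+\kappa g_1'+\kappa^2g_2+f_0'+\kappa f_1 .
\]
Here all functions have compact support in $(0,\infty)$. An operator
$D$ of order $p$ maps $L^2(S^{n-1})$ to $H^{-p}(S^{n-1})$. Therefore,
for almost every $t$, the sum of $g_l(t)^2$ over the basis is
$\lesssim\int|G|^2d\theta$, and the sum of $f_l(t)^2$ is
$\lesssim e^{-2t}\int|F|^2d\theta$. So it suffices to prove that
\begin{equation}\label{mode}
\|e^h\rho qw\|\lesssim\|e^h\rho\Gamma\|,\qquad
\Gamma=|g_0|+|g_1|+|g_2|+\tau^{-1}(|f_0|+|f_1|),
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(dt)$.

Put $y=w-g_0$, $z=D_+y-(n-2)g_0-\kappa g_1-f_0$ and $M=\tau+k$. Since
$\partial_t=D_-+\bar k$ and $\partial_t^2=D_-D_++(n-2)D_-+\bar k^2$,
\[
D_-z=\bar k^2g_0+\kappa\bar kg_1+\kappa^2g_2+\bar kf_0+\kappa f_1 .
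\]
In particular $z,y\in H^1$, and
\begin{equation}\label{zy}
|D_-z|\lesssim M^2\Gamma,\qquad|D_+y-z|\lesssim M\Gamma .
\end{equation}
Let $\phi=e^h\rho M^{-3/2}$. By \eqref{slow} and \eqref{w2},
$\phi'/\phi\ge\tau-d\ge\tau/2$. Hence
\[
-\int\phi^2zD_-z\,dt=\int\phi^2\Big(\bar k+\frac{\phi'}\phi\Big)z^2dt
\ge\frac12\int\phi^2Mz^2dt .
\]
The Cauchy--Schwarz inequality gives
$\|e^h\rho M^{-1}z\|\le2\|e^h\rho M^{-2}D_-z\|$. With \eqref{zy} this
yields
\begin{equation}\label{ell}
\|e^h\rho M^{-1}D_+y\|\lesssim\|e^h\rho\Gamma\|.
\end{equation}

Next let $V=e^h\rho M^{-1}y$ and $m=(\tau'+(\tau-k)^2)^{1/2}$. Then
\[
e^h\rho M^{-1}D_+y=V'+(k-\tau)V-\beta V,\qquad
\beta=\frac{\rho'}\rho-\frac{\tau'}M,
\]
and an integration by parts shows that
$\|V'+(k-\tau)V\|^2=\|V'\|^2+\|mV\|^2$. For $t<T_1$ we have
$|\beta|\le d/2\le m/2$, and for $t>T_1$ we have $\beta=0$. Thus
\[
\|mV\|\le2\|e^h\rho M^{-1}D_+y\|.
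\]
Finally $d\le8m$ on both intervals, so
$qM\le2d+|k-\tau|\le17m$. Together with \eqref{ell} this proves
\eqref{mode} for $y$, and hence for $w=y+g_0$.\eproof

Two applications of Lemma~\ref{lem-lap} give the estimate for the
Lam\'e operator.

\begin{lemma}\label{lem-lame}
There are $A$ and $C$, depending only on $n,M_0,\delta_0$, such that
the following holds for all $N\ge N_0(A,\omega)$. Assume \eqref{coef}
in $B_1$. If $v\in H^1$ and $f,g\in L^2$ have compact support in
$B_1\setminus\{0\}$ and $\div\sigma(v)=f+\div g$, then
\begin{equation}\label{carl2}
\|q^2\nabla v\|_h\le C\big(\|g\|_h+\|sf\|_h\big).
\end{equation}
\end{lemma}

\pf. Now $\lesssim$ involves constants depending only on
$n,M_0,\delta_0$. Extend $b=1/\mu$ by continuity to $\overline{B_1}$,
and by $b(x)=b(x/|x|)$ for $|x|>1$. Fix $0\le\eta\in C_0^\infty(B_1)$
with integral one, and define
\[
\tilde b(x)=s(x)^{-n}\int\eta\Big(\frac{x-y}{s(x)}\Big)b(y)\,dy,
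\qquad0<|x|<1 .
\]
We have $|\nabla s|=(1+\tau'/\tau)/\tau\le1$. The kernel has integral
one, so we may subtract a constant from $b$ when differentiating it.
This gives
\[
|\tilde b|\lesssim1,\qquad|b-\tilde b|+s|\nabla\tilde b|\lesssim\omega(s).
\]
Computing the divergence of $\tilde b(\sigma(v)-g)$, we find that
\begin{equation}\label{red}
\Delta v+\nabla\big((1+\lambda/\mu)\div v\big)=\div G+F,
\end{equation}
where $G=(b-\tilde b)\sigma(v)+\tilde bg$ and
$F=\tilde bf+(\sigma(v)-g)\nabla\tilde b$. By \eqref{w1},
\begin{equation}\label{GF}
|G|+s|F|\lesssim A^{-1}q^2|\nabla v|+|g|+s|f| .
\end{equation}

Let $p=(2+\lambda/\mu)\div v$, $\zeta_{ij}=\partial_jv_i-\partial_iv_j$
and $H=\div G+F$. The divergence and the curl of \eqref{red} are
\[
\Delta p=\div H,\qquad\Delta\zeta_{ij}=\partial_jH_i-\partial_iH_j .
\]
Since $|\div v|\lesssim|p|$, Lemma~\ref{lem-lap} with $\rho=1$ yields
\[
\|q\div v\|_h+\|q\zeta\|_h\lesssim\|G\|_h+\|sF\|_h .
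\]
Moreover
$\Delta\partial_lv_i=\sum_j\partial_l\partial_j\zeta_{ij}+\partial_l\partial_i\div v$,
so Lemma~\ref{lem-lap} with $\rho=q$ yields
\[
\|q^2\nabla v\|_h\lesssim\|q\div v\|_h+\|q\zeta\|_h .
\]
We combine these inequalities with \eqref{GF} and choose $A$ so large
that the term $A^{-1}\|q^2\nabla v\|_h$ is absorbed.\eproof

\section{Proof of Theorem \ref{thm2} and Theorem \ref{thm1}(a)}\label{sec3}

In this section constants depend on $n,M_0,\delta_0,\omega$ only. We
need the Caccioppoli inequality
\begin{equation}\label{cacc}
\|\nabla(\eta u)\|_{L^2}\le C\|(|\eta|+|\nabla\eta|)u\|_{L^2},\qquad
\eta\in C_0^\infty(B_1),
\end{equation}
for solutions of \eqref{lame}. To see that bounded $\lambda$ suffices,
note that for $v\in H^1_0(B_1)$ and $x_0\in B_1$,
\begin{align*}
&\int\mu(x_0)(\nabla v+(\nabla v)^t):\nabla v+\lambda(\div v)^2\,dx\\
&\qquad=\int\frac{\mu(x_0)}2|\nabla v-(\nabla v)^t|^2
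+(\lambda+2\mu(x_0))(\div v)^2\,dx,
\end{align*}
while
$\int|\nabla v|^2dx=\int\frac12|\nabla v-(\nabla v)^t|^2+(\div v)^2\,dx$.
By the uniform continuity of $\mu$, the form $\int\sigma(v):\nabla v$
is therefore coercive on functions with small support. A partition of
unity gives G\aa rding's inequality, and \eqref{cacc} follows on
testing \eqref{lame} with $\eta^2u$.

Let $A$ be as in Lemma~\ref{lem-lame}, and let $N\ge N_0$ be chosen
below. For $0<R<1$ put
\[
H(R)=e^{h(t)},\qquad K(R)=R^{-1-n/2}q(t)^2H(R),\qquad t=\log(1/R).
\]
By \eqref{slow} and \eqref{w2}, the function $q^2e^h$ increases with
$t$.

Fix $0<r\le1/4$. Let $0\le\chi\le1$ be smooth, equal to $1$ for
$r/2\le|x|\le3/4$, and equal to $0$ for $|x|\le r/4$ and for
$|x|\ge7/8$, with $|\nabla\chi|\le C/|x|$. Then $v=\chi u$ satisfies
$\div\sigma(v)=f+\div g$, with $f=\sigma(u)\nabla\chi$ and
$g=\sigma(v)-\chi\sigma(u)$. We have $|g|\le C|\nabla\chi||u|$ and
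$s\le|x|$. Hence \eqref{carl2} and \eqref{cacc} give
\[
\|q^2\nabla v\|_h\le C(E_{in}+E_{out}),
\]
where
\[
E_{in}=r^{-1-n/2}H(r/4)\|u\|_r,\qquad E_{out}=H(3/4)\|u\|_1 .
\]
Since $v$ vanishes near the origin,
$e^tv(t)=-\int_t^\infty e^{t-t'}e^{t'}\partial_tv(t')\,dt'$. Young's
inequality then gives
\[
\int_{B_R}|v|^2|x|^{-n-2}dx\le\int_{B_R}|\nabla v|^2|x|^{-n}dx,
\]
and so $K(R)\|v\|_R\le\|q^2\nabla v\|_h$. For $r\le R\le1/2$ we also
have $\|u\|_R\le\|v\|_R+\|u\|_r$ and $K(R)\|u\|_r\le E_{in}$. Thus
\begin{equation}\label{main}
K(R)\|u\|_R\le C_2(E_{in}+E_{out}),\qquad r\le R\le1/2,
\end{equation}
with $C_2$ independent of $N$ and $r$.

We now choose $N$. From $\tau'/\tau\le\tau/36$ we get
$\tau\le Ne^{h/36}$, hence $q^2\ge\tau^{-2}\ge N^{-2}e^{-h/18}$. As $h$
is convex and $h(0)=0$, we have $h(\log\frac43)\le\frac12h(\log2)$.
Since $h(\log2)\ge N\log2$, it follows that
\[
\frac{K(1/2)}{H(3/4)}\ge N^{-2}e^{\frac49h(\log2)}\ge N^{-2}e^{N/4}.
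\]
Take $N=C_1N(u)$, with $C_1\ge N_0$ so large that
$N^{-2}e^{N/4}\ge2C_2e^{N(u)}$. Then
$2C_2E_{out}\le K(1/2)\|u\|_{1/2}$, and \eqref{main} with $R=1/2$ shows
that $E_{out}\le E_{in}$. Now \eqref{main} with $R=2r$ gives
\[
K(2r)\|u\|_{2r}\le2C_2r^{-1-n/2}H(r/4)\|u\|_r .
\]
By \eqref{w1}, $H(r/4)\le8^{\Phi+1}H(2r)$ and $q^{-1}\le\Phi+1$. This
proves \eqref{doub}. Iterating \eqref{doub} and using
$\|u\|_1\le e^{N(u)}\|u\|_{1/2}\le e^{\Phi}\|u\|_{1/2}$, we obtain
\eqref{order} after increasing $C$. Theorem~\ref{thm2} is proved.

For Theorem~\ref{thm1}(a), suppose that $u$ vanishes to infinite order
at $x_0$, and let $R\le1$ be such that
$\overline{B_R(x_0)}\subset\Omega$. The rescaled coefficients
$\lambda(x_0+Rx)$, $\mu(x_0+Rx)$ satisfy \eqref{coef} in $B_1$. So
\eqref{order} forces $u=0$ in $B_{R/2}(x_0)$. The set of points at
which $u$ vanishes to infinite order is therefore both open and closed
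in $\Omega$, and $u\equiv0$.\eproof

\section{Proof of Theorem \ref{thm3} and Theorem \ref{thm1}(b)}\label{sec4}

By Lemma~\ref{lem-ode}(ii), Theorem~\ref{thm1}(b) is contained in
Theorem~\ref{thm3}. We first construct a solution of \eqref{belt} in
$\C$ and then pass to the Lam\'e system.

Write $z=e^{-t+i\theta}$, $P=\bar z^2\db^2$ and $Q=z^2\partial^2$. For
$z\ne0$, equation \eqref{belt} is the same as $PW=\nu\overline{QW}$. On
the coefficient of $e^{im\theta}$ these operators act as
\begin{equation}\label{PQ}
P_m=\tfrac14(\partial_t+m)(\partial_t+m+2),\qquad
Q_m=\tfrac14(\partial_t-m)(\partial_t-m+2).
\end{equation}
Let $\tau,s,q,d$ be given on $[0,T)$ by \eqref{ode} and \eqref{sqd}
with $A=a$, and let $\Phi=\Phi_a(N)$. In this section $\lesssim$ and
$\approx$ involve absolute constants. We take $N\ge N_0(a,\omega)$ so
large that $q(0)=(a\omega(1/N))^{1/2}$ is below a small absolute
constant.

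\medskip\noindent{\bf Step 1. The positive frequencies.}
Put $t_0=0$ and define $t_{j+1}$ by $\int_{t_j}^{t_{j+1}}d(t)\,dt=1$,
as long as this gives $t_{j+1}<T$. Recall that $\tau'/\tau\le d/6$. If
$\Phi=\infty$, it follows that the sequence is infinite and
$t_j\to T$. If $\Phi<\infty$, there is a last point $t_J$, and
$\tau(t_J)\ge e^{-1/6}\Phi$. Let $s_j,q_j,d_j$ be the values of
$s,q,d$ at $t_j$, and let $k_j=\lceil\tau(t_j)\rceil$. By
\eqref{slow} and $\tau'=d^2$,
\begin{equation}\label{nodes}
\begin{gathered}
t_{j+1}-t_j\approx1/d_j\le1/2,\qquad d_{j+1}\approx d_j,\qquad
d_j/k_j\approx q_j\le q_0,\\
0<k_{j+1}-k_j\lesssim d_j,\qquad k_{j+1}\le2k_j .
\end{gathered}
\end{equation}
Let $\psi(t)$ be the continuous piecewise linear function with
$\psi(0)=0$ whose slope changes from $k_j$ to $k_{j+1}$ at
$(t_j+t_{j+1})/2$, and nowhere else. If $\Phi=\infty$, we set
$\psi=\infty$ on $[T,\infty)$. Define $c_j>0$ by
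$c_je^{-k_jt}=e^{-\psi(t)}$ near $t_j$.

Write $\varrho=|z|^2=e^{-2t}$ and $\varrho_j=e^{-2t_j}$. Let
$\hat\chi_l(\varrho)$ be the continuous function with
$\hat\chi_l(\varrho_j)=\delta_{lj}$ which is affine between consecutive
points $\varrho_j$, constant for $\varrho\ge\varrho_0$, and, if
$\Phi<\infty$, constant for $\varrho\le\varrho_J$. For a small absolute
constant $\gamma>0$, let
\[
I_j=\{t:|e^{-2t}-\varrho_j|\le\gamma\varrho_j/d_j\}.
\]
Then $\psi'=k_j$ on $I_j$, and
$\operatorname{dist}(I_j,I_{j+1})\gtrsim1/d_j$. On each $I_j$ replace
$\hat\chi_l$ by its convolution in $\varrho$ with an even mollifier of
radius $\gamma\varrho_j/(2d_j)$. This changes nothing near the ends of
$I_j$, so we obtain smooth functions $\chi_l(\varrho)$ with
$\chi_l''=0$ outside the $I_j$ and near their ends. On $I_j$ we have
$\chi_l=0$ unless $|l-j|\le1$, and
\begin{equation}\label{chi}
|\chi_l-\delta_{lj}|\lesssim\gamma,\qquad
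|\varrho^p\chi_l^{(p)}|\lesssim\gamma^{1-p}d_j^p\quad(p=1,2,3).
\end{equation}
By \eqref{nodes}, $c_le^{-k_lt}\lesssim e^{-\psi(t)}$ on the support of
$\chi_l$. We define
\[
W^+=\sum_l\frac{c_l}{k_l(k_l-1)}\,z^{k_l}\chi_l(|z|^2),
\]
with $W^+=0$ for $t\ge T$ if $\Phi=\infty$. Observe that
\begin{equation}\label{PQz}
P(z^k\chi)=z^k\varrho^2\chi'',\qquad
Q(z^k\chi)=z^k\big(k(k-1)\chi+2k\varrho\chi'+\varrho^2\chi''\big).
\end{equation}
So $PW^+=0$ outside the intervals $I_j$, and on $I_j$ the term with
$l=j$ dominates $QW^+$.

To make this precise, let $\mathcal A_j$ be the space of functions
$f=\sum_{m\in\Z}f_m(t)e^{im\theta}$, with $f_m\in C^1(I_j)$, for which
\[
\|f\|_{(j)}=\sum_m\Big[\Big(1+\frac{|m|}{k_j}\Big)\sup_{I_j}|f_m|
+\frac1{k_j}\sup_{I_j}|f_m'|\Big]<\infty .
\]
It is a Banach algebra with $\|fg\|_{(j)}\le\|f\|_{(j)}\|g\|_{(j)}$.
Complex conjugation is an isometry of $\mathcal A_j$. The projections
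$\Pi_{>k}$ and $\Pi_{\le0}$ onto the frequencies $m>k$ and $m\le0$ have
norm one. On $I_j$ we write
\begin{equation}\label{fE}
PW^+=e^{-\psi}e^{ik_j\theta}F_j,\qquad
QW^+=e^{-\psi}e^{ik_j\theta}(1+E_j).
\end{equation}
The factor $c_le^{\psi-k_lt}e^{i(k_l-k_j)\theta}$ equals $1$ for $l=j$,
and has norm $\lesssim1$ in $\mathcal A_j$ for $l=j\pm1$. If
$q_0\le\gamma$, it follows from \eqref{nodes}, \eqref{chi} and
\eqref{PQz} that $\|F_j\|_{(j)}\lesssim\gamma^{-1}q_j^2$ and
$\|E_j\|_{(j)}\lesssim\gamma$. We now fix $\gamma$ so that
\begin{equation}\label{fE2}
\|E_j\|_{(j)}\le1/8,\qquad\|F_j\|_{(j)}\lesssim q_j^2 .
\end{equation}
The same estimates show that $W^+$ and its derivatives in $(t,\theta)$
up to order two are $\lesssim e^{-\psi}$.

Finally, let $t\le t'$ with $t'\in I_l$, and let $j$ be the first index
such that $t\le\max I_j$. Then
\begin{equation}\label{growth}
\psi(t')-\psi(t)\ge3(t'-t)+(l-j)\log4 .
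\end{equation}
Indeed $\psi'\ge6$, and across each gap between consecutive intervals
$\psi$ increases by $\gtrsim1/q_0$. In particular, if $\Phi=\infty$,
then $\psi\to\infty$ as $t\uparrow T$. So $W^+\in C^2(\C)$ in both
cases.

\medskip\noindent{\bf Step 2. The nonpositive frequencies.}
These can be solved for from the inside outwards, with no compatibility
conditions.

\begin{lemma}\label{lem-neg}
Let $S_j\in\mathcal A_j$ contain only frequencies $m\le0$, vanish near
the ends of $I_j$, and satisfy $\sup_j\|S_j\|_{(j)}\le1$. Put
$U=e^{-\psi}S_j$ for $t\in I_j$, and $U=0$ for all other $t\in\R$.
There is a $C^2$ solution $W^-$ of $PW^-=U$, depending linearly on
$(S_j)$, which contains only frequencies $m\le0$ and vanishes for
$t\ge\sup\bigcup_jI_j$. Its derivatives in $(t,\theta)$ of order at
most two are $\lesssim e^{-\psi}$, and
\begin{equation}\label{QW}
\sup_j\|e^\psi QW^-\|_{(j)}\lesssim1 .
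\end{equation}
\end{lemma}

\pf. Let $U_m$ and $S_{l,m}$ be the Fourier coefficients of $U$ and
$S_l$. By \eqref{growth} and $k_l\le2^lk_0$, both $U_m$ and $U_m'$ tend
to zero as $t\uparrow T$ if $\Phi=\infty$. Hence $U_m\in C_0^1(\R)$ in
both cases. Put
\[
\alpha_m(t)=\sup_{\xi\ge0}e^{3\xi}|U_m(t+\xi)|,\qquad
\beta_m(t)=\sup_{\xi\ge0}e^{3\xi}|U_m'(t+\xi)| .
\]
With $j$ as in \eqref{growth}, we have
\begin{equation}\label{ab}
\begin{aligned}
e^{\psi(t)}\alpha_m(t)&\le\sum_{l\ge j}4^{j-l}\sup_{I_l}|S_{l,m}|,\\
e^{\psi(t)}\beta_m(t)&\le\sum_{l\ge j}4^{j-l}\sup_{I_l}
\big(|S_{l,m}'|+k_l|S_{l,m}|\big).
\end{aligned}
\end{equation}
For $m\le0$ define
\[
W_m(t)=\int_0^\infty K_m(\xi)U_m(t+\xi)\,d\xi,\qquad
K_m(\xi)=2e^{m\xi}(e^{2\xi}-1).
\]
Since $K_m(0)=0$ and $K_m'(0)=4$, formula \eqref{PQ} gives
$P_mW_m=U_m$. From $0\le K_m\le4\xi e^{(m+2)\xi}$ and
$K_m'=mK_m+4e^{(m+2)\xi}$ we get
\[
\int_0^\infty|K_m^{(p)}|e^{-3\xi}d\xi\lesssim(1+|m|)^{p-2},\qquad p=0,1,2 .
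\]
Consequently
\begin{equation}\label{Wm}
\sum_{p=0}^2(1+|m|)^{2-p}|W_m^{(p)}|\lesssim\alpha_m,\qquad
\sum_{p=0}^2(1+|m|)^{2-p}|W_m^{(p+1)}|\lesssim\beta_m .
\end{equation}
The $\alpha_m$ are nonincreasing, and
$\sum_m\alpha_m\lesssim e^{-\psi}$ by \eqref{ab}. So
$W^-=\sum_{m\le0}W_me^{im\theta}$ converges in $C^2$ on every
half-cylinder $t\ge t_*$, with the asserted bounds. By \eqref{Wm},
$|Q_mW_m|\lesssim\alpha_m$ and $|(Q_mW_m)'|\lesssim\beta_m$. Using
\eqref{ab} and $\psi'=k_j$ on $I_j$, we conclude that
\[
\|e^\psi QW^-\|_{(j)}\lesssim\sum_{l\ge j}4^{j-l}\frac{k_l}{k_j}\|S_l\|_{(l)}
\le\sum_{l\ge j}2^{j-l}\le2 .
\]
\eproof

\noindent{\bf Step 3. The coefficient.}
Let $\mathcal B$ be the set of sequences $Y=(Y_j)$ with
$\|Y_j\|_{(j)}\le1/8$. It is complete for the distance
$\sup_j\|Y_j-\tilde Y_j\|_{(j)}$. Given $Y\in\mathcal B$, put
$Z_j=\overline{E_j+Y_j}$, so that $\|Z_j\|_{(j)}\le1/4$, and consider
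the equation
\begin{equation}\label{nu}
\nu_j=2\Re\big[e^{2ik_j\theta}F_j-\Pi_{>k_j}(\nu_jZ_j)\big]
\end{equation}
for real $\nu_j\in\mathcal A_j$. The linear operator on the right has
norm at most $1/2$, so the Neumann series gives a unique solution. By
\eqref{fE2}, it satisfies
\begin{equation}\label{nub}
\|\nu_j\|_{(j)}\lesssim q_j^2,\qquad
\|\nu_j[Y]-\nu_j[\tilde Y]\|_{(j)}\lesssim q_j^2\|Y_j-\tilde Y_j\|_{(j)} .
\end{equation}
The operator acts at each $t$ separately. Hence $\nu_j$, like $F_j$,
vanishes near the ends of $I_j$. The function $e^{2ik_j\theta}F_j$ has
only the frequencies $k_j+k_l>k_j$, $|l-j|\le1$. Thus the bracket in
\eqref{nu} equals $\Pi_{>k_j}\nu_j$, that is,
\begin{equation}\label{toep}
\Pi_{>k_j}\big(\nu_j(1+Z_j)\big)=e^{2ik_j\theta}F_j .
\end{equation}

Now set
\[
S_j=\Pi_{\le0}\big(e^{-ik_j\theta}\nu_j(1+Z_j)\big),
\]
let $W^-$ be given by Lemma~\ref{lem-neg}, and define
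$Y_j^*=e^\psi e^{-ik_j\theta}QW^-$ on $I_j$. By \eqref{QW} and
\eqref{nub}, we have $\sup_j\|Y_j^*\|_{(j)}\lesssim q_0^2$, and the map
$Y\mapsto Y^*$ has Lipschitz constant $\lesssim q_0^2$. As $q_0$ is
small, this map has a fixed point in $\mathcal B$.

For the fixed point let $W=W^++W^-$, and let $\nu=\sum_j\nu_j$, each
$\nu_j$ being extended by zero. On $I_j$, \eqref{fE} gives
\[
\nu\,\overline{QW}=e^{-\psi}e^{-ik_j\theta}\nu_j(1+Z_j).
\]
The positive frequencies of the right-hand side add up to $PW^+$, by
\eqref{toep}. The remaining ones add up to $e^{-\psi}S_j=PW^-$. Outside
the $I_j$, both $PW$ and $\nu$ vanish. Near $z=0$ we have $W=0$ if
$\Phi=\infty$, and $W=cz^{k_J}$ with $c>0$ otherwise. Therefore
$W\in C^2(\C)$, and \eqref{belt} holds in all of $\C$.

On $I_j$ we have $|z|/k_j\approx s_j$, and $q_j^2=a\omega(s_j)$. So
\eqref{nub} gives $|\nu_j|\lesssim a\omega(s_j)$ and
$|\nabla\nu_j|\lesssim a\omega(s_j)/s_j$ in $\C$. By the concavity of
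$\omega$,
\[
|\nu_j(z)-\nu_j(z')|\lesssim a\omega(s_j)\min\{1,|z-z'|/s_j\}
\le a\omega(|z-z'|).
\]
The supports of the $\nu_j$ are disjoint, and hence
\begin{equation}\label{numod}
|\nu|\lesssim a,\qquad|\nu(z)-\nu(z')|\lesssim a\,\omega(|z-z'|).
\end{equation}

\medskip\noindent{\bf Step 4. Passage to the Lam\'e system.}
In the plane we identify $u$ with $u_1+iu_2$. Then
$\div u=2\Re\partial u$, and \eqref{lame} reads
\begin{equation}\label{cplx}
\partial(\mu\,\db u)+\db\big((\lambda+\mu)\Re\partial u\big)=0 .
\end{equation}
Let $\kappa_0=\lambda_0+\mu_0$ and $\kappa_1=\lambda_0+3\mu_0$. For
small $a$ we define
\[
u=\db\big(\kappa_0\overline W-\kappa_1W\big),\qquad
\mu=\frac{\mu_0\kappa_0(1+\nu)}{\kappa_0-\kappa_1\nu},\qquad
\lambda=\kappa_0-\mu .
\]
(For $\nu=0$ this is the classical Kolosov--Muskhelishvili
representation.) Then $u\in C^1(\C)$, and \eqref{belt} gives
$\db u=(\kappa_0-\kappa_1\nu)\overline{\partial^2W}$. Since
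$\kappa_0-\kappa_1=-2\mu_0$, we obtain
\[
\mu\,\db u=\mu_0\kappa_0\,\db^2(W+\overline W),\qquad
(\lambda+\mu)\Re\partial u=-\mu_0\kappa_0\,\partial\db(W+\overline W).
\]
So \eqref{cplx} holds in the sense of distributions. Near the origin,
$u=0$ if $\Phi=\infty$. Otherwise $u$ is a nonzero multiple of
$\bar z^{k_J-1}$ there, and $k_J-1\ge e^{-1/6}\Phi-1\ge\Phi/2$.

It remains to estimate the growth of $u$. From now on $c,C>0$ may
depend on $n,\lambda_0,\mu_0$. We have $|u|\le Ce^{t-\psi(t)}$, so
$|u|\le C8^{k_0}$ for $|z|\le8$. For $|z|>3/2$ we have $\nu=0$ and
$QW=z^{k_0}+QW^-$. As $QW^-$ has no positive frequencies, Parseval's
identity gives
\[
\int_{2<|z|<3}|\db u|^2\ge\kappa_0^2\int_{2<|z|<3}|z|^{2k_0-4}\ge c .
\]
The Caccioppoli inequality in the annulus $3/2<|z|<7/2$, where the
coefficients are constant, now shows that
$\int_{|z|<7/2}|u|^2\ge c$.

Finally, for $x\in\R^n$ let $z=8(x_1+ix_2)$. The vector field
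$(u_1(z),u_2(z),0,\dots,0)$ solves \eqref{lame} in $\R^n$ with the
coefficients $\lambda(z),\mu(z)$. The function $\mu$ depends smoothly
on $\nu$ near $\nu=0$, and $\omega(8r)\le8\omega(r)$. So \eqref{numod}
implies \eqref{near} once $a$ is small in terms of
$\lambda_0,\mu_0,\varepsilon$. The ball $B_{1/2}$ contains the set
where $|z|<7/2$ and $x_3^2+\dots+x_n^2<1/64$. Hence this vector field
satisfies $\|u\|_{1/2}\ge c$ and $\|u\|_1\le C8^{k_0}$. Since
$k_0\le N+1$, we get $N(u)\le CN$. This proves Theorem~\ref{thm3}, and
with it Theorem~\ref{thm1}(b).\eproof

\end{document}
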